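\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}

\numberwithin{equation}{section}

\title[Integer Points on Hyperelliptic Curves]{Schmidt's Conjecture and Integer Points on Hyperelliptic Curves of Even Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\Z[x]$ have even degree $n\geq 4$, height at most $H\geq 3$, and distinct roots of absolute value at most $\rho\geq 1$. We prove that $y^2=f(x)$ has $O_n(\rho^{1/2}(\log H)^4)$ integer solutions. This establishes Schmidt's conjecture on integer points for all such curves with bounded roots. We also bound the number of integer points on the quadratic twists of such a curve polynomially in the Mordell--Weil rank. The proofs rest on versions of the inequalities of Mumford and Vojta in which the angle is arbitrarily close to a right angle.
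\end{abstract}

\maketitle

\section{Introduction}

By Siegel's theorem, an affine curve of positive genus has finitely many integer points. General bounds for their number come mainly from two sources. One may reduce to unit equations, which introduces a class group \cite{ES,Sch}, or one may pack the points in the Mordell--Weil lattice, which gives a bound exponential in the rank \cite{Bom,DGH,HV}. Corvaja and Zannier \cite{CZ} found a third approach for curves with at least three points at infinity. This paper concerns hyperelliptic curves with two points at infinity.

Let $f\in\Z[x]$ be a polynomial of degree $n$ with leading coefficient $a$ and no repeated roots, and let $H\geq 3$ bound the absolute values of its coefficients. We write $\cN(f)$ for the number of $(x,y)\in\Z^2$ with $y^2=f(x)$, and $\omega(b)$ for the number of primes dividing an integer $b\neq 0$. The standard estimate for $\cN(f)$ has the following shape:

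\begin{theorem}[Evertse--Silverman \cite{ES}]
\label{ESth}
Suppose that $n\geq 3$, and let $L$ be the field generated by three roots of $f$. For a constant $c$ depending only on $n$,
\begin{align*}
\cN(f)\leq c^{\,\omega(a\disc f)+1}\,4^{\rk_2\Cl(L)}.
\end{align*}
\end{theorem}

Schmidt \cite{Sch} conjectured that an irreducible plane curve of positive genus, of given degree and of height $H$, has $O(H^\epsilon)$ integer points for every $\epsilon>0$. The first factor in Theorem \ref{ESth} is of this size. The known general bounds for the second are fixed powers of the discriminant of $L$ (see \cite{BSTTTZ}), and lead to a power of $H$ whose exponent grows with $n$. Our main theorem avoids the class group when $n$ is even:

\begin{theorem}
\label{main}
Suppose that $n\geq 4$ is even and that the complex roots of $f$ have absolute value at most $\rho$, where $\rho\geq 1$. Then
\begin{align*}
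\cN(f)\ll_n \rho^{1/2}(\log H)^4.
\end{align*}
\end{theorem}

Since every root has absolute value at most $2H/|a|$, we obtain:

\begin{corollary}
\label{cSch}
If $n\geq 4$ is even, then $\cN(f)\ll_n (H/|a|)^{1/2}(\log H)^4$. In particular, Schmidt's conjecture holds for any family of curves $y^2=f(x)$ of degree $n$ in which $|a|\geq H^{1-o(1)}$.
\end{corollary}

No hypothesis is made on the Galois group of $f$, on its splitting field, or on the rank of the Jacobian. For arbitrary $f$ of even degree the corollary gives $\cN(f)\ll_{n,\epsilon}H^{1/2+\epsilon}$. To our knowledge, neither statement was previously known. We do not prove Schmidt's conjecture in full: curves of odd degree are not treated, and when $f$ has large roots our bound remains a power of $H$.

Theorem \ref{main} also bears on Hilbert's Irreducibility Theorem in two parameters. If $F\in\Z[t,x]$ is not a constant times a square, the large sieve shows that $y^2-F(t,x)$ is reducible at $O(B^{3/2}\log B)$ integer points with $|t|,|x|\leq B$ \cite[Ch.~13]{Serre}. Applying Corollary \ref{cSch} to $F(t,\cdot)$ for each large $|t|$, and counting trivially for the finitely many other $t$, gives the following.

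\begin{corollary}
\label{cHIT}
Let $F\in\Z[t,x]$ have degree $e$ in $t$, even degree $n\geq 4$ in $x$, and nonzero discriminant with respect to $x$. Suppose that the monomial $t^ex^n$ occurs in $F$. Then for $B\geq 2$ there are $\ll_F B(\log B)^4$ integer points with $|t|,|x|\leq B$ at which $F(t,x)$ is a square.
\end{corollary}

The exponent of $B$ cannot be lowered, as one sees by taking $F(t,0)$ to be a square.

The main step toward Theorem \ref{main} is a count of the large solutions, which we carry out for all quadratic twists at once. For an integer $d\neq 0$, let $\cN_d(f)$ be the number of integer solutions of
\begin{align}
\label{twist}
dy^2=f(x),
\end{align}
let $J_d$ be the Jacobian of this curve, and put $R=\rk J_d(\Q)+2$.

\begin{theorem}
\label{large}
Let $n\geq 4$ be even. There is a constant $c_1=c_1(n)$ such that \eqref{twist} has $\ll_n R^2\log R$ integer solutions with $|x|\geq H^{c_1R}$.
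\end{theorem}

When $f$ is fixed and $d$ varies, Theorem \ref{ESth} bounds $\cN_d(f)$ exponentially in $\omega(d)$, and the packing arguments bound it exponentially in $R$. Theorem \ref{large} makes both bounds polynomial.

\begin{theorem}
\label{twistth}
Fix $f$ of even degree $n\geq 4$. For every integer $d\neq 0$,
\begin{align*}
\cN_d(f)\ll_f R^2\log R\ll_f(\omega(d)+2)^2\log(\omega(d)+2).
\end{align*}
If the $abc$ conjecture is true, then $\cN_d(f)\ll_f 1$.
\end{theorem}

Thus a quadratic field of discriminant $D$ occurs $O_f((\log|D|)^2)$ times among all the fields $\Q(\sqrt{f(x)})$, $x\in\Z$. Pell's equation shows that this fails for $n=2$.

We prove Theorem \ref{large} by showing that two large solutions in the same quadrant make an angle of nearly $90^\circ$ or more in the Mordell--Weil lattice, both when their heights are close and when they are far apart. The two cases refine the inequalities of Mumford \cite{Mum} and Vojta \cite{Voj}, respectively. The use of integrality to widen the angle is familiar for elliptic curves; see Helfgott and Venkatesh \cite{HV}. The inequality needed for distant heights is established in Section \ref{slopes}, and Theorem \ref{large} is deduced in Section \ref{largeproof}. Section \ref{applications} handles the small solutions and completes the proofs of Theorems \ref{main} and \ref{twistth}.

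\section{Denominators of slopes of chords}
\label{slopes}

From now on $n=2m\geq 4$, and implied constants depend only on $n$ unless indicated otherwise. We write $h$ for the absolute logarithmic Weil height. Let $\alpha_1,\ldots,\alpha_n$ be the roots of $f$. We may take $\rho=\max\{1,|\alpha_1|,\ldots,|\alpha_n|\}$, so that $\rho\leq 2H$. Define
\begin{align*}
\phi(u)=\prod_{i=1}^n(1-\alpha_iu)^{1/2}=\sum_{l\geq 0}\phi_lu^l,\qquad \phi_0=1.
\end{align*}
Then $f(x)=a\,(x^m\phi(1/x))^2$ for $|x|>\rho$. On the disc $|u|<1/\rho$ we have $|\phi|\leq 2^m$. Together with $\sqrt{1+4u}\in\Z[[u]]$, this gives
\begin{align}
\label{phicoef}
|\phi_l|\leq 2^m\rho^l,\qquad (4a)^l\phi_l\in\Z.
\end{align}

Let $C$ be the smooth projective curve with affine equation $w^2=f(x)$, and let $\iota$ be the involution $w\mapsto -w$. On $C\times C$ we use coordinates $(X_1,W_1)$ and $(X_2,W_2)$. We denote the diagonal by $\Delta$, the graph of $\iota$ by $\Gamma$, and the pullback of $\cO_{\mathbb{P}^1\times\mathbb{P}^1}(i,j)$ under $(X_1,X_2)$ by $\cO(i,j)$. The section $X_1-X_2$ of $\cO(1,1)$ has divisor $\Delta+\Gamma$.

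Call an integer solution $(x,y)$ of \eqref{twist} \emph{positive} if $x\geq 4\rho$ and $y>0$. We identify it with the point $(x,y\sqrt d)\in C(\Qbar)$, for a fixed choice of $\sqrt d$. Given distinct positive solutions $P_1=(x_1,y_1)$ and $P_2=(x_2,y_2)$, put $h_i=\log x_i$, and let $q(P_1,P_2)$ be the denominator of the rational number
\begin{align*}
d\left(\frac{y_1-y_2}{x_1-x_2}\right)^2,
\end{align*}
which is the squared slope of the chord joining them. Trivially $q(P_1,P_2)\leq(x_1-x_2)^2$. When $x_2$ is much larger than $x_1$, the exponent can be nearly halved.

\begin{theorem}
\label{slopeth}
There is a constant $c_0=c_0(n)$ with the following property. If $0<\eta\leq 1/n$ and $P_1,P_2$ are positive solutions with
\begin{align*}
h_1\geq c_0\eta^{-6}\log H,\qquad h_2\geq 2\eta^{-4}h_1,
\end{align*}
then
\begin{align*}
\log q(P_1,P_2)\leq h_1+h_2+O\bigl(\eta\sqrt{h_1h_2}\bigr).
\end{align*}
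\end{theorem}

The argument is modelled on Bombieri's proof \cite{Bom} of Vojta's inequality. The additional feature is that the auxiliary function is invariant under $\iota\times\iota$ and vanishes to high order at infinity, as in Runge's method. Two standard results will be used. The first follows from \cite[Th.~1]{BV} and Hadamard's inequality, after discarding dependent equations.

\begin{lemma}[Siegel's lemma]
\label{siegel}
Suppose that nonzero linear forms $\ell_1,\ldots,\ell_M$ with integer coefficients have a common kernel of dimension $s\geq 1$. Then the kernel contains a nonzero integer vector whose entries have absolute value at most $(\prod_i\|\ell_i\|_2)^{1/s}$.
\end{lemma}

\begin{lemma}[Roth's lemma {\cite[Lemma~6.3.7]{BG}}]
\label{roth}
Let $N\in\Q[X_1,X_2]$ be nonzero with partial degrees at most $d_1,d_2\geq 1$, let $x_1,x_2\in\Q$, and let $0<\sigma\leq 1/2$. Suppose that $d_2\leq\sigma d_1$ and that $d_ih(x_i)\geq\sigma^{-1}(h(N)+8d_1)$ for $i=1,2$. Then $\partial_1^i\partial_2^jN(x_1,x_2)\neq 0$ for some $i,j\geq 0$ with $i/d_1+j/d_2\leq 4\sqrt\sigma$.
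\end{lemma}

\begin{proof}[Proof of Theorem \ref{slopeth}]
Let $T$ be sufficiently large in terms of all the data, and set
\begin{align*}
e_i=\left\lceil\frac{T}{h_i}\right\rceil,\qquad k=\left\lceil\frac{\eta T}{\sqrt{h_1h_2}}\right\rceil,\qquad D_i=e_i+k,\qquad\tau=1-m\eta^2.
\end{align*}
Then $e_2\leq k\leq e_1$ and $T\leq e_ih_i\leq 2T$, and $k^2=(\eta^2+o(1))e_1e_2$ as $T\to\infty$.

Put $Z=W_1W_2$ and $\cR=\Z[X_1,X_2]\oplus\Z[X_1,X_2]Z$. The ring $\cR\otimes\Q$ consists of the regular functions on the affine part of $C\times C$ that are defined over $\Q$ and invariant under $\iota\times\iota$. The function
\begin{align*}
K=\left(\frac{W_1-W_2}{X_1-X_2}\right)^2=\frac{f(X_1)+f(X_2)-2Z}{(X_1-X_2)^2}
\end{align*}
is also invariant, and its only pole on the affine part is a double pole along $\Gamma$.

\emph{Step 1: vanishing along $\Gamma$.}
Let $V_0$ be the space of functions $\Phi=F+GZ$ with $F,G\in\Q[X_1,X_2]$, $\deg_{X_i}F\leq D_i$ and $\deg_{X_i}G\leq D_i-m$. These are sections of $\cO(D_1,D_2)$, and $\dim V_0=2D_1D_2+O(e_1)$. Let $V_l\subset V_0$ be the subspace vanishing to order at least $l$ along $\Gamma$.

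The conormal bundle of $\Gamma\cong C$ is $\Omega_C\cong x^*\cO(m-2)$. Hence $V_l/V_{l+1}$ embeds in $H^0(C,x^*\cO(b))$, where $b=D_1+D_2+l(m-2)$. The involution $\iota\times\iota$ fixes each element of $V_l$ and induces $\iota$ on $\Gamma$, so the image lies in one of the two eigenspaces for $\iota$. These eigenspaces are spanned by the $x^i$ with $i\leq b$ and by the $x^iw$ with $i\leq b-m$, so each has dimension at most $b+1$. Summing over $l<2k$,
\begin{align}
\label{dimV}
\begin{split}
\dim V_{2k}&\geq 2D_1D_2-2k(D_1+D_2)-2(m-2)k^2-O(e_1)\\
&=2e_1e_2-2(m-1)k^2-O(e_1).
\end{split}
\end{align}

A function $\Phi\in V_0$ lies in $V_{2k}$ exactly when $\Xi=\Phi K^k$ lies in $\cR\otimes\Q$. In that case $\Xi=F'+G'Z$, where $F'$ and $G'$ have degree at most $D_i+nk$ in $X_i$, and
\begin{align}
\label{system1}
\Phi\cdot(f(X_1)+f(X_2)-2Z)^k=(X_1-X_2)^{2k}\,\Xi.
\end{align}
We view \eqref{system1} as a linear system in the coefficients of $F,G,F',G'$. It consists of $O(e_1k)$ equations, with integer coefficient vectors of norm $H^{O(k)}$, and the map $(\Phi,\Xi)\mapsto\Phi$ identifies its solution space with $V_{2k}$.

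\emph{Step 2: vanishing at infinity.}
On the region $|X_1|,|X_2|>\rho$ we choose the branch
\begin{align*}
Z=a(X_1X_2)^m\phi(1/X_1)\phi(1/X_2).
\end{align*}
Its value at $(x_1,x_2)$ is $dy_1y_2$, because $y_1,y_2>0$ and $d$ has the sign of $a$. On this branch each $\Phi\in V_0$ has an expansion
\begin{align*}
\Phi=X_1^{D_1}X_2^{D_2}\sum_{i,j\geq 0}\gamma_{ij}X_1^{-i}X_2^{-j}.
\end{align*}
Here $\gamma_{ij}$ is a linear form in the coefficients of $F$ and $G$. By \eqref{phicoef}, the coefficients of this form have absolute value at most $4^mH\rho^{i+j}$ and denominator dividing $(4a)^{i+j}$. We impose the conditions
\begin{align}
\label{system2}
\gamma_{ij}=0\qquad\text{whenever}\qquad\frac{i}{e_1}+\frac{j}{e_2}<2\tau.
\end{align}
After clearing denominators, these are $2\tau^2e_1e_2+O(e_1)$ equations with integer coefficient vectors of norm $H^{O(e_1)}$.

Since $\tau^2\leq 1-m\eta^2$, it follows from \eqref{dimV} that the common solutions of \eqref{system1} and \eqref{system2} form a space of dimension at least $(2\eta^2-o(1))e_1e_2\geq\eta^2e_1e_2$. Lemma \ref{siegel} provides a solution with $\Phi,\Xi\in\cR$ and $\Phi\neq 0$, for which the largest absolute value $\|\Phi\|$ of a coefficient of $F$ or $G$ satisfies
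\begin{align}
\label{heightPhi}
\log\|\Phi\|\ll\frac{e_1k\cdot k+e_1e_2\cdot e_1}{\eta^2e_1e_2}\log H\ll\eta^{-2}e_1\log H\ll\frac{\eta^4T}{c_0}.
\end{align}

\emph{Step 3: an upper bound.}
We now have $|\gamma_{ij}|\leq e^{O(\eta^2T)}\rho^{i+j}$ for all $i,j$. If $\gamma_{ij}\neq 0$, then $ih_1+jh_2\geq 2\tau T$ by \eqref{system2}. As $\log(4\rho)\leq\eta^2h_1$ for $c_0$ large, this implies
\begin{align*}
\left(\frac{2\rho}{x_1}\right)^i\left(\frac{2\rho}{x_2}\right)^j\leq 2^{-i-j}e^{-2(1-\eta^2)\tau T}.
\end{align*}
On the polydisc $|X_1-x_1|,|X_2-x_2|\leq 1$ we have $x_i/2\leq|X_i|\leq 2x_i$, and therefore
\begin{align*}
\log|\Phi|\leq D_1h_1+D_2h_2-2(1-\eta^2)\tau T+O(\eta^2T)=k(h_1+h_2)+O(\eta^2T).
\end{align*}
Let $\Phi_{ij}$ be the coefficient of $(X_1-x_1)^i(X_2-x_2)^j$ in the Taylor series of $\Phi$. Cauchy's inequalities give, for all $i$ and $j$,
\begin{align}
\label{upper}
\log|\Phi_{ij}|\leq k(h_1+h_2)+O(\eta^2T).
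\end{align}

\emph{Step 4: a nonzero Taylor coefficient.}
The polynomial $F^2-G^2f(X_1)f(X_2)=\Phi\cdot(F-GZ)$ is nonzero and vanishes to order at least $2k$ along $\Gamma$. It therefore equals $(X_1-X_2)^{2k}N$ for a nonzero polynomial $N$ with partial degrees at most $2e_1$ and $2e_2$. By \eqref{heightPhi} and Gelfond's inequality \cite[Lemma~1.6.11]{BG},
\begin{align*}
h(N)+16e_1\ll\eta^4T/c_0.
\end{align*}
Also $e_2\leq\eta^4e_1$. If $c_0$ is large enough, Lemma \ref{roth} applies with $d_i=2e_i$ and $\sigma=\eta^4$. Near $(x_1,x_2)$, the polynomial $N$ is $\Phi$ times a holomorphic function. Consequently, if we choose $(i,j)$ with $\Phi_{ij}\neq 0$ and $i/e_1+j/e_2$ minimal, then $i/e_1+j/e_2\leq 8\eta^2$, and so
\begin{align}
\label{index}
ih_1+jh_2\leq 16\eta^2T.
\end{align}

\emph{Step 5: divisibility.}
For $\nu=1,2$, the substitution $X_\nu=x_\nu+4f(x_\nu)s_\nu$ turns $f(X_\nu)/f(x_\nu)$ into an element of $1+4s_\nu\Z[s_\nu]$. It therefore turns $Z$ into an element of $dy_1y_2\,\Z[[s_1,s_2]]$, and maps $\cR$ into $\Z[[s_1,s_2]]$. With $\mu=(4f(x_1))^i(4f(x_2))^j$, we conclude that $\mu\Phi_{ij}$ and $\mu\Xi_{ij}$ are integers.

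The function $K$ is holomorphic at $(x_1,x_2)$, so the minimality of $(i,j)$ gives $\Xi_{ij}=K(P_1,P_2)^k\Phi_{ij}$. The denominator of $K(P_1,P_2)$ is $q=q(P_1,P_2)$. Thus $q^k$ divides the nonzero integer $\mu\Phi_{ij}$. Since $\log|\mu|\ll ih_1+jh_2$, the bounds \eqref{upper} and \eqref{index} yield
\begin{align*}
k\log q\leq k(h_1+h_2)+O(\eta^2T).
\end{align*}
The theorem follows on dividing by $k\geq\eta T/\sqrt{h_1h_2}$.
\end{proof}

\section{Proof of Theorem \ref{large}}
\label{largeproof}

Our first task is to express the N\'eron--Tate pairing through $q(P_1,P_2)$. Let $J$ be the Jacobian of $C$. Let $\cP=s^*\Theta-p_1^*\Theta-p_2^*\Theta$ be the Poincar\'e class on $J\times J$, where $\Theta$ is a theta divisor, $s$ is the sum map and $p_1,p_2$ are the projections. Its canonical height $\hat h_{\cP}$ is a positive definite symmetric bilinear form on $J(\Qbar)\otimes\mathbb{R}$. Define $\pi:C\to J$ by $\pi(P)=[P-\iota P]$, and put
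\begin{align*}
\langle P_1,P_2\rangle=\tfrac12\hat h_{\cP}(\pi(P_1),\pi(P_2)),\qquad|P|^2=\langle P,P\rangle.
\end{align*}
For a solution $P$ of \eqref{twist}, the point $\pi(P)$ lies in the image of $J_d(\Q)$ under the isomorphism $J_d\cong J$ over $\Q(\sqrt d)$. So we may regard the solutions as vectors in a Euclidean space of dimension at most $R$.

\begin{lemma}
\label{pairing}
For distinct positive solutions $P_1$ and $P_2$,
\begin{align*}
\langle P_1,P_2\rangle&=\log q(P_1,P_2)-h_1-h_2+O(\log H).
\end{align*}
For every positive solution $P=(x,y)$, we have $|P|^2=(n-2)\log x+O(\log H)$.
\end{lemma}

\begin{proof}
If $C$ is embedded in $J$ using a base point $P_0$, then $\cP$ restricts to the class $-\Delta+C\times P_0+P_0\times C$ \cite[Th.~A.8.2.1]{HS}. By bilinearity,
\begin{align*}
(\pi\times\pi)^*\cP=2\Gamma-2\Delta=\cO(2,2)-4\Delta.
\end{align*}
Consider the following sections of $\cO(m,m)$:
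\begin{align*}
(X_1-X_2)X_1^iX_2^j\quad(0\leq i,j<m),\qquad W_1-W_2,\qquad W_1X_2^m-W_2X_1^m.
\end{align*}
They generate the ideal of $\Delta$ where $X_1,X_2\neq\infty$. Passing to the coordinates $(1/x,w/x^m)$ shows the same where $X_1,X_2\neq 0$. At the remaining points, one of the sections of the first kind is nonzero. Hence they define a morphism $\Psi$ from $C\times C$ to a projective space with $\Psi^*\cO(1)=\cO(m,m)-\Delta$, and
\begin{align}
\label{classes}
(\pi\times\pi)^*\cP=4\Psi^*\cO(1)-\cO(2n-2,2n-2).
\end{align}
We claim that for all $Q_1,Q_2\in C(\Qbar)$,
\begin{align}
\label{heightid}
\langle Q_1,Q_2\rangle=2h(\Psi(Q_1,Q_2))-(n-1)\bigl(h(x(Q_1))+h(x(Q_2))\bigr)+O(\log H).
\end{align}

Only the dependence of the error on $f$ needs proof, and for this we use the argument of Silverman and Tate \cite{Sil}. Let $U$ be the affine variety of polynomials of degree $n$ with nonzero discriminant. Its coordinate ring is generated by the coefficients and $1/(a\disc f)$, and in these coordinates our $f$ has height $O(\log H)$.

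Let $Y\to U$ be projective, and let $s_0,\ldots,s_l$ be sections generating a line bundle $\mathcal{L}$ on $Y$. Then $\bigoplus_{e\geq 0}H^0(Y,\mathcal{L}^e)$ is a finite module over $\cO(U)[s_0,\ldots,s_l]$, so every section of $\mathcal{L}$ satisfies a monic homogeneous equation over this ring. Estimating the roots of these equations at each place, we see that two generating systems of $\mathcal{L}$ define heights which differ by $O(\log H)$ on the fibre over $f$. Every line bundle on $Y$ is a difference of globally generated ones. Thus heights on the fibre over $f$ are well defined, additive, and functorial for $U$-morphisms, up to $O(\log H)$.

Now $C$, $J$, $\cP$, $\pi$ and $\Psi$ all extend to the universal family over $U$. Since $\operatorname{Pic}U=0$, the seesaw principle shows that \eqref{classes} and the relation $[2]^*\cP=4\cP$ hold over $U$. Tate's telescoping sum, applied to the second relation, gives $\hat h_{\cP}=h_{\cP}+O(\log H)$. The first relation then gives \eqref{heightid}.

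For distinct positive solutions, write $w_i=y_i\sqrt d$. Then $\Psi(P_1,P_2)$ has homogeneous coordinates $x_1^ix_2^j$ $(0\leq i,j<m)$, $\kappa$ and $\kappa'$, where
\begin{align*}
\kappa=\frac{w_1-w_2}{x_1-x_2},\qquad\kappa'=\frac{w_1x_2^m-w_2x_1^m}{x_1-x_2}=\kappa x_2^m-w_2\frac{x_1^m-x_2^m}{x_1-x_2}.
\end{align*}
At a finite place $v$ the largest of these has absolute value $\max\{1,|\kappa|_v\}$, so the finite places contribute $\frac12\log q(P_1,P_2)$ to the height. Under any complex embedding, $w_i=\sqrt a\,x_i^m\phi(1/x_i)$ with the same choice of $\sqrt a$ for $i=1,2$. We have $\phi'(u)\ll\rho$ for $|u|\leq 1/(4\rho)$. The mean value theorem, applied to $x^m\phi(1/x)$ for $\kappa$ and to $\phi$ for $\kappa'$, shows that
\begin{align*}
|\kappa|,\ |\kappa'|\ll|a|^{1/2}\rho\,(x_1x_2)^{m-1}.
\end{align*}
Therefore
\begin{align*}
2h(\Psi(P_1,P_2))=\log q(P_1,P_2)+(n-2)(h_1+h_2)+O(\log H),
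\end{align*}
and \eqref{heightid} gives the first assertion. For the second, $\Psi(P,\iota P)=(0:\cdots:0:1:x^m)$ has height $m\log x$, and we apply \eqref{heightid} to $|P|^2=-\langle P,\iota P\rangle$.
\end{proof}

The other ingredient is a simple case of the linear programming bound for spherical codes \cite{DGS}.

\begin{lemma}
\label{code}
Let $v_1,\ldots,v_M$ be unit vectors in a Euclidean space of dimension at most $R$, with $\langle v_i,v_j\rangle\leq 1/(2R)$ for $i\neq j$. Then $M\leq 4R$.
\end{lemma}

\begin{proof}
The matrix $t_{ij}=\langle v_i,v_j\rangle$ is positive semidefinite, with trace $M$ and rank at most $R$. Hence $\sum_{i,j}t_{ij}\geq 0$ and $\sum_{i,j}t_{ij}^2\geq M^2/R$. It follows that
\begin{align*}
\frac{M^2}{2R}\leq\sum_{i,j}(t_{ij}+1)\left(t_{ij}-\frac{1}{2R}\right)\leq 2M,
\end{align*}
where the second inequality holds because the terms with $i\neq j$ are at most $0$.
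\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Replacing $f(x)$ by $f(-x)$ changes neither $H$ nor $R$. Using this and the symmetry $y\mapsto -y$, it is enough to count positive solutions with $\log x\geq c_1R\log H$. If $c_1\geq 1$ is large enough, these satisfy $|P|^2\geq\log x$ by Lemma \ref{pairing}. Take two of them, with $h_1<h_2$. We claim that
\begin{align}
\label{angle}
\langle P_1,P_2\rangle\leq\frac{\sqrt{h_1h_2}}{2R}\leq\frac{|P_1||P_2|}{2R}
\end{align}
in each of the following cases, where $c_2=c_2(n)$ is sufficiently large:
\begin{enumerate}
\item $h_2\leq\beta h_1$, where $\beta=1+1/(4R)$;
\item $h_1\geq c_2R^6\log H$ and $h_2\geq c_2R^4h_1$.
\end{enumerate}
For $c_1$ large, the term $O(\log H)$ in Lemma \ref{pairing} is at most $h_1/(4R)$. So it suffices to show that
\begin{align*}
\log q(P_1,P_2)-h_1-h_2\leq\frac{\sqrt{h_1h_2}}{4R}.
\end{align*}
In case (1) this follows from $q(P_1,P_2)\leq x_2^2$. In case (2) it follows from Theorem \ref{slopeth}, with $\eta$ a small constant multiple of $1/R$.

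For an integer $\nu\geq 0$, let $S_\nu$ be the set of positive solutions with
\begin{align*}
\beta^\nu\leq\frac{\log x}{c_1R\log H}<\beta^{\nu+1}.
\end{align*}
Choose an integer $\nu_0\ll R\log R$ with $\beta^{\nu_0-1}\geq c_2R^5$. By case (1) and Lemma \ref{code}, each of $S_0,\ldots,S_{\nu_0-1}$ has at most $4R$ elements. Next, take the union of the $S_\nu$ over all $\nu\geq\nu_0$ in a fixed residue class modulo $\nu_0$. Any two of its elements fall under case (1) or case (2), so by \eqref{angle} this union also has at most $4R$ elements. Altogether there are at most $8R\nu_0\ll R^2\log R$ solutions.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{twistth}}
\label{applications}

Both proofs use the usual bound from $2$-descent. The class number enters it only through its logarithm, which is why a polynomial dependence on $R$ suffices.

\begin{lemma}
\label{rank}
We have $R\ll\log H+\omega(d)$.
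\end{lemma}

\begin{proof}
The splitting field $L$ of $f$ has degree at most $n!$ and is unramified at the primes not dividing $a\disc f$. Its discriminant, and hence its class number, is therefore at most $H^{O(1)}$ in absolute value. Let $S$ consist of the places of $L$ that are archimedean or divide $2ad\disc f$, so that $\#S\ll\log H+\omega(d)$. Then $J_d$ has good reduction outside $S$, and its $2$-torsion is rational over $L$. By Kummer theory, $J_d(L)/2J_d(L)$ embeds in $L(S,2)^{n-2}$, where $L(S,2)\subset L^*/L^{*2}$ is the group of classes with even valuation outside $S$. The dimension of $L(S,2)$ over $\mathbb{F}_2$ is at most $\#S+\rk_2\Cl(L)$.
\end{proof}

The small solutions are counted by the determinant method of Bombieri and Pila \cite{BP}, combined with the $p$-adic estimate of Heath-Brown \cite{HB} at many primes simultaneously, as in Salberger \cite{Sal}. Because $n$ is even, $y$ has a Laurent expansion at infinity, and the size of $x$ drops out of the main term.

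\begin{lemma}
\label{small}
The equation $y^2=f(x)$ has $O(\rho^{1/2}\log H)$ integer solutions with $|x|\leq 4\rho$. For $X\geq 4\rho$, it has $O(\rho^{1/2}\log H+\log X)$ integer solutions with $X\leq|x|\leq 2X$.
\end{lemma}

\begin{proof}
In the first range put $X=4\rho$. By symmetry we need only count solutions with $y\geq 0$ and, in the second range, $x>0$. Let $D\geq\log(HX)$ be an integer, and suppose that there are more than $2D+n$ such solutions. If $F,G\in\Q[x]$ have degree less than $D$ and are not both zero, then $F^2-G^2f$ is a nonzero polynomial of degree less than $2D+n$. Thus the $2D$ functions
\begin{align*}
x^j,\quad x^jy\qquad(0\leq j<D)
\end{align*}
are linearly independent on our solutions. We may then choose $2D$ solutions at which their values form a matrix with nonzero integer determinant $\Omega$. We index the rows by the solutions.

Let $p\nmid 2a\disc f$ be prime. The affine curve is smooth modulo $p$, and by Weil's bound it has at most $p+n\sqrt p$ points over $\mathbb{F}_p$. On the residue disc of each point, $x$ and $y$ are power series over $\Z_p$ in a parameter ranging over $p\Z_p$. So if $b$ rows come from one residue disc, every $b\times b$ minor formed from them is divisible by $p^{b(b-1)/2}$. Laplace expansion and the Cauchy--Schwarz inequality give
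\begin{align*}
\operatorname{ord}_p\Omega\geq\frac{2D^2}{p+n\sqrt p}-D.
\end{align*}
We multiply by $\log p$ and sum over these primes $p\leq D$. The omitted primes contribute at most $\log\log H+O(1)$ to $\sum(\log p)/p$, so the estimates of Mertens and Chebyshev give
\begin{align}
\label{detlower}
\log|\Omega|\geq 2D^2\bigl(\log D-\log\log H-O(1)\bigr).
\end{align}

We next show that
\begin{align}
\label{detupper}
\log|\Omega|\leq D^2\log\rho+O(D^2).
\end{align}
In the first range this is immediate from $|\Omega|\leq(2D)!\,(4\rho)^{D(D-1)}H^{O(D)}$.

In the second range, $a>0$ and $y=\sqrt a\,x^m\phi(1/x)$. Put $v=x/\rho$ and $V=X/\rho\geq 4$. Divide the column $x^j$ by $\rho^j$, the column $x^jy$ by $\sqrt a\,\rho^{j+m}$, and each row by its value of $v^{D+m}$. The product of the factors removed is at most
\begin{align*}
a^{D/2}\rho^{D(D-1)+mD}(2V)^{2D(D+m)}.
\end{align*}
By \eqref{phicoef}, each column is now given by a power series in $1/v$ with coefficients of absolute value at most $2^m$. By the Cauchy--Binet formula, the remaining determinant is bounded in absolute value by
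\begin{align*}
(2D)!^2\,2^{2mD}\sum_{0\leq l_1<\cdots<l_{2D}}V^{-l_1-\cdots-l_{2D}}\leq(2D)!^2\,2^{2mD}\cdot 2V^{-D(2D-1)}.
\end{align*}
The total exponent of $V$ is $2D(D+m)-D(2D-1)=(n+1)D$. As $\log(HX)\leq D$, this proves \eqref{detupper}.

Comparing \eqref{detlower} with \eqref{detupper}, we find that $D\leq c_3\rho^{1/2}\log H$ for some $c_3=c_3(n)>0$. Hence the number of solutions is at most $2D+n$ for $D=\lceil c_3\rho^{1/2}\log H+\log(HX)\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $d=1$, so that $R\ll\log H$ by Lemma \ref{rank}. Theorem \ref{large} shows that there are $O((\log H)^3)$ solutions with $|x|\geq H^{c_1R}$. The others satisfy $|x|\leq 4\rho$ or lie in one of $O((\log H)^2)$ ranges $X\leq|x|\leq 2X$ with $X\geq 4\rho$ and $\log X\ll(\log H)^2$. By Lemma \ref{small},
\begin{align*}
\cN(f)\ll\rho^{1/2}(\log H)^3+(\log H)^4,
\end{align*}
which implies the stated bound.
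\end{proof}

\begin{proof}[Proof of Theorem \ref{twistth}]
In this proof the implied constants may depend on $f$. Lemma \ref{rank} gives $R\ll\omega(d)+2$. There are at most $n$ solutions with $y=0$. Suppose that there is a solution with $y\neq 0$ and $|x|<H^{c_1R}$. Then $|d|\leq|f(x)|$, so
\begin{align*}
\log|d|\ll R\ll\omega(d)+2.
\end{align*}
Since $\omega(d)=o(\log|d|)$, this bounds $|d|$, and hence $R$ and $|x|$, in terms of $f$. Thus all but $O(1)$ solutions are counted by Theorem \ref{large}, and the unconditional bounds follow.

For the last assertion we may assume that $d$ is squarefree, by absorbing square factors into $y$. By what was just proved, we may also assume that $|d|$ is large. The $abc$ conjecture implies that when $f(x)\neq 0$, the product of the primes dividing $f(x)$ is $\gg_\epsilon|x|^{n-1-\epsilon}$ (see \cite{Gra}). For a solution with $y\neq 0$, this product is at most $|dy|=|df(x)|^{1/2}$. As $n\geq 4$, it follows that $|x|\leq|d|$.

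Put $\lambda=\log|d|$. By symmetry, it now suffices to bound the number $M$ of positive solutions $P_1,\ldots,P_M$ for which $\log x$ lies in a given subinterval of $[0,\lambda]$ of length $\lambda/(2n)$. Let $g_{ij}=\gcd(d,x_i-x_j)$. For $i\neq j$ we have $q(P_i,P_j)\leq(x_i-x_j)^2/g_{ij}$, so Lemma \ref{pairing} gives
\begin{align*}
\langle P_i,P_j\rangle\leq\frac{\lambda}{2n}-\log g_{ij}+O(1).
\end{align*}
If a prime $p$ divides $d$ but not $a$, then the $x_i$ occupy at most $n$ residue classes modulo $p$. Hence $p$ divides $g_{ij}$ for at least $M^2/n-M$ ordered pairs with $i\neq j$. Therefore
\begin{align*}
0\leq\sum_{i,j}\langle P_i,P_j\rangle\leq\frac{M^2\lambda}{2n}-\frac{M^2\lambda}{n}+O(M\lambda+M^2).
\end{align*}
Since $\lambda$ is large, $M\ll 1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSTTTZ}
M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao, \emph{Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. \textbf{33} (2020), 1087--1099.

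\bibitem{Bom}
E.~Bombieri, \emph{The Mordell conjecture revisited}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{17} (1990), 615--640.

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BP}
E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{BV}
E.~Bombieri and J.~Vaaler, \emph{On Siegel's lemma}, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem{CZ}
P.~Corvaja and U.~Zannier, \emph{On the number of integral points on algebraic curves}, J. Reine Angew. Math. \textbf{565} (2003), 27--42.

\bibitem{DGS}
P.~Delsarte, J.~M. Goethals, and J.~J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{DGH}
V.~Dimitrov, Z.~Gao, and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. (2) \textbf{194} (2021), 237--298.

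\bibitem{ES}
J.-H. Evertse and J.~H. Silverman, \emph{Uniform bounds for the number of solutions to $Y^n=f(X)$}, Math. Proc. Cambridge Philos. Soc. \textbf{100} (1986), 237--248.

\bibitem{Gra}
A.~Granville, \emph{$ABC$ allows us to count squarefrees}, Internat. Math. Res. Notices (1998), no.~19, 991--1009.

\bibitem{HB}
D.~R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem{HV}
H.~A. Helfgott and A.~Venkatesh, \emph{Integral points on elliptic curves and 3-torsion in class groups}, J. Amer. Math. Soc. \textbf{19} (2006), 527--550.

\bibitem{HS}
M.~Hindry and J.~H. Silverman, \emph{Diophantine geometry: an introduction}, Graduate Texts in Mathematics, vol.~201, Springer, 2000.

\bibitem{Mum}
D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem{Sal}
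P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. (3) \textbf{126} (2023), 1092--1133.

\bibitem{Sch}
W.~M. Schmidt, \emph{Integer points on curves of genus 1}, Compositio Math. \textbf{81} (1992), 33--59.

\bibitem{Serre}
J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{Sil}
J.~H. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem{Voj}
P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. (2) \textbf{133} (1991), 509--548.

\end{thebibliography}

\end{document}
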